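\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[section]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[a4paper,margin=1in]{geometry}

\title{Approximating Treewidth on Minors of Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\heading}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\floatname{algorithm}{Pseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We study whether approximating the treewidth $k$ of a large graph can be reduced to approximating the treewidth of graphs of size polynomial in $k$. Lokshtanov, Panolan, Ramanujan and Saurabh (STOC 2017) asked for a reduction of this kind that loses only a constant factor, that is, for a constant-factor approximate Turing kernel for {\sc Treewidth}.

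We give one. For every fixed $\eps>0$, our algorithm turns an $\alpha$-approximation oracle into a $(3+\eps)\alpha$-approximation. It runs in expected polynomial time and never errs. All its queries are minors of the input graph with $O(k^3\log^{3/2}k)$ vertices and edges.

The proof also gives two structural results. Every graph of treewidth $k$ has a minor of size $O(k^3)$ and treewidth $\Omega(k)$; the sparsifier of Chekuri and Chuzhoy has size $O(k^4\log^8k)$ and loses a polylogarithmic factor. Every graph with $r$ terminals has a minor with at most $r^4$ edges that preserves exactly the size of a minimum vertex cut between any two sets of terminals.
\end{abstract}

\vspace{2mm}
\noindent
{\bf Classification: Graph algorithms; lossy kernelization; graph minors}

\section{Introduction}

\heading{Motivation}
In the {\sc Treewidth} problem we are given a graph $G$ on $n$ vertices and look for a tree decomposition of minimum width. We write $k=\tw(G)$, and we assume $k\ge2$ in asymptotic bounds.

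Each of the usual approaches to NP-hard problems meets an obstacle here. In polynomial time one can reach ratio $O(\sqrt{\log k})$~\cite{fhl}, but the Small Set Expansion hypothesis excludes a constant ratio~\cite{wapl}. The classical constant-factor algorithms take time $2^{O(k)}n^{O(1)}$~\cite{rs,korhonen}. Finally, the problem has no polynomial kernel unless ${\rm NP}\subseteq{\rm coNP/poly}$~\cite{bdfh,drucker}.

This leaves room for preprocessing that gives up a constant factor. In the paper that introduced lossy kernelization, Lokshtanov, Panolan, Ramanujan and Saurabh~\cite{lossy} asked whether {\sc Treewidth} has a constant-factor approximate kernel of polynomial size, or at least such a \emph{Turing} kernel. The latter is a polynomial-time algorithm that may call an oracle for {\sc Treewidth} on graphs of size $k^{O(1)}$. If the oracle is $\alpha$-approximate, the output must be $O(\alpha)$-approximate.

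We answer the question about Turing kernels positively, with a zero-error randomized algorithm. We do not resolve the version in which only one small instance is allowed.

\heading{Reductions}
Turing kernels resemble the method of Cygan, Kowalik, Pilipczuk and Wykurz~\cite{ckpw} for exponential-time approximation, whose terminology we use. A \emph{reducer} produces smaller instances of the same problem, any available algorithm solves them, and a \emph{merger} builds a solution of the original instance with a controlled loss. For {\sc Bandwidth}, their reducer halves the graph by identifying nearby vertices, and the loss is a factor of $9$. Smaller instances are then obtained by repetition.

For {\sc Treewidth}, contracting and deleting edges is a natural reducer, because a minor never has larger treewidth. However, losses multiply under repetition, and we have to go all the way from size $n$ to size $k^{O(1)}$. We therefore use shrinking steps that lose nothing the merger needs. The merger pays a factor of $3+\eps$, and pays it only once.

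\heading{Small Minors}
What the merger needs is the size of minimum vertex cuts between subsets of a set $W$ of $r$ vertices, taken from one bag. There are $4^r$ pairs of subsets, so we cannot afford to protect them one at a time.

Instead we attach to each minor an irreducible variety of $r\times r$ matrices that determines all these cut sizes. The variety can only shrink when we pass to a minor, and its dimension is at most $r^2$. We use this bound twice. First, at most $r^2$ pairs ever have to be repaired, since each repair raises the dimension. Second, a repair costs at most $r^2$ edges, since a longer chain of minimum cuts can be shortened without changing the variety. The result is a minor with at most $r^4$ edges that preserves all the cut sizes (Theorem~\ref{th:cuts}).

Running our reduction with an exact oracle shows that every graph has a small minor of comparable treewidth, a \emph{treewidth sparsifier}. Table~\ref{tab:results} lists the bounds.

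\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|c|c|l|}\hline
Source & Treewidth kept & Size & Construction\\ \hline\hline
Chekuri, Chuzhoy~\cite{cc} & $\Omega(k/\mathrm{polylog}\,k)$ & $O(k^4\log^8k)$ & polynomial time, degree 3\\ \hline
Theorem~\ref{th:sparsifier} & $\ge(k+1)/3-1$ & $O(k^4)$ & exact oracle\\ \hline
Theorem~\ref{th:sparsifier} & $\ge(k+1)/(3+\eps)-1$ & $O(k^3/\eps)$ & exact oracle\\ \hline
Corollary~\ref{cor:poly} & $\Omega(k/\sqrt{\log k})$ & $O(k^3\log^{3/2}k)$ & polynomial time\\ \hline
\end{tabular}
\end{center}
\caption{Small minors of a graph of treewidth $k$. The polynomial-time constructions are randomized. Our minors need not have bounded degree.}
\label{tab:results}
\end{table}

\heading{Related Work}
Approximate Turing kernels were formalized by Hols, Kratsch and Pieterse~\cite{hkp}, who found them for several problems \emph{parameterized} by treewidth. Lossy kernels are also known for deleting few vertices to reach constant treewidth~\cite{sw}. Neither result concerns computing the treewidth itself.

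The closest structural result is that of Chekuri and Chuzhoy~\cite{cc} in Table~\ref{tab:results}. One of their tools is a minor of size $O(r^4)$ that preserves disjoint paths for \emph{two} pairs of terminal sets. We preserve all pairs within the same bound. For minors that keep the treewidth exactly, Lagergren~\cite{lagergren} proved a size bound doubly exponential in $k^5$. To our knowledge, no polynomial bound was known for keeping a constant fraction of it.

Kratsch and Wahlstr\"om~\cite{kw} showed that some $O(r^3)$ vertices contain a minimum vertex cut for every pair of terminal sets. The graph obtained by bypassing the other vertices is in general not a minor, and bypassing can increase the treewidth. So that graph is not suitable as a query.

Several of our ingredients are classical. The relation between disjoint paths and ranks of generic matrices comes from the theory of gammoids~\cite{mason,ip}. Our reduced graphs are analogous to critical planar electrical networks~\cite{cim}. Lemma~\ref{lem:chain} is a graph version of a known fact on nested separations in matroids~\cite{ggw}. Shortening a linked sequence of separations is a standard way to bound obstructions~\cite{lagergren}; our contribution there is to count dimensions instead of states. The merger is the improvement step of Bellenbaum and Diestel~\cite{bd}, which Korhonen~\cite{korhonen} turned into an algorithm.

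\heading{Organization of the Paper}
Section~\ref{sec:cuts} constructs minors that preserve vertex cuts. Section~\ref{sec:reduction} defines reductions with an oracle, and Section~\ref{sec:treewidth} gives the reduction for {\sc Treewidth}. Section~\ref{sec:remarks} discusses consequences and limits. Two proofs that follow known arguments are in the Appendix.

\section{Vertex Cuts}
\label{sec:cuts}

Graphs are undirected and may have loops and parallel edges. Fix a set $W$ of $r$ \emph{terminals}. In each graph of this section, unless stated otherwise, every terminal is placed at a vertex. Several terminals may share a vertex. Where a vertex or a set of vertices is expected, terminals stand for the vertices that carry them.

A \emph{minor} is obtained by deleting some edges and contracting some others. Terminals follow their vertices, and contracting a loop means deleting it. The order of these operations does not matter, and the edges of the minor form a subset of the original edges. We keep isolated vertices for now and discard them at the end.

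A \emph{separation} of $H$ is a pair $(L,R)$ with $L\cup R=V(H)$ and no edge between $L\setminus R$ and $R\setminus L$. Its \emph{order} is $|L\cap R|$. For $A,B\subseteq W$, not necessarily disjoint, let $\kappa_H(A,B)$ be the maximum number of vertex-disjoint $A$--$B$ paths. By Menger's theorem this is the minimum order of a separation with $A\subseteq L$ and $B\subseteq R$.

Deleting or contracting one edge never increases $\kappa_H(A,B)$, because disjoint paths lift to the original graph. It decreases $\kappa_H(A,B)$ by at most one, because a separation lifts with at most one more vertex in $L\cap R$.

\subsection{One pair of sets (warm-up)}

Fix $H$, $A$ and $B$, and let $q=\kappa_H(A,B)$. An edge is \emph{$(A,B)$-essential} if at least one of the two operations on it, deletion or contraction, decreases $\kappa_H(A,B)$. We first show that the essential edges can be arranged along one chain of minimum cuts.

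Let $E=E(H)$. For $Y\subseteq E$ let $V(Y)$ be the set of ends of edges in $Y$, and put
\[
L(Y)=A\cup V(Y),\qquad R(Y)=B\cup V(E\setminus Y),\qquad S(Y)=L(Y)\cap R(Y).
\]
An $A$--$B$ path starts in $L(Y)$ and ends in $R(Y)$. All edges at a vertex outside $R(Y)$ belong to $Y$. Hence the path uses only edges of $Y$ until it first reaches $R(Y)$, and it does so in a vertex of $S(Y)$. It follows that $|S(Y)|\ge q$. We call $Y$ \emph{tight} if $|S(Y)|=q$.

The same argument, applied from both ends of a path, gives the following property.

\begin{proposition}
\label{prop:cross}
Let $Y$ be tight and let $\pi_1,\ldots,\pi_q$ be disjoint $A$--$B$ paths. Then $S(Y)$ consists of one vertex $s_i$ of each $\pi_i$. The edges of $\pi_i$ before $s_i$ are in $Y$, and the edges after $s_i$ are not.\qed
\end{proposition}

\begin{lemma}
\label{lem:chain}
If $H$ has $N\ge1$ edges that are $(A,B)$-essential, then there are tight sets $Y_0\subsetneq Y_1\subsetneq\dots\subsetneq Y_N$.
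\end{lemma}

\begin{proof}
We have $|S(Y)|=|L(Y)|+|R(Y)|-|A\cup B\cup V(E)|$, and both $|L(Y)|$ and $|R(Y)|$ are submodular functions of $Y$. Tight sets minimize $|S(Y)|$, so they are closed under union and intersection.

Let $f=uv$ be essential. We claim that there is a set $Z\subseteq E\setminus\{f\}$ such that both $Z$ and $Z\cup\{f\}$ are tight. In each of the two cases below we find a pair $(L,R)$ with $A\subseteq L$ and $B\subseteq R$. We then let $Z$ consist of the edges other than $f$ with both ends in $L$. All edges outside $Z\cup\{f\}$ will have both ends in $R$.

Suppose that deleting $f$ decreases $\kappa$. Take a separation $(L,R)$ of $H-f$ of order $q-1$. It is not a separation of $H$, so we may assume $u\in L\setminus R$ and $v\in R\setminus L$. Then $S(Z)\subseteq(L\cap R)\cup\{u\}$ and $S(Z\cup\{f\})\subseteq(L\cap R)\cup\{v\}$, so both sets are tight.

Suppose that contracting $f$ decreases $\kappa$. Take a separation of $H/f$ of order $q-1$, and let $(L,R)$ be its preimage in $H$. The order of $(L,R)$ is at least $q$, so it equals $q$ and $u,v\in L\cap R$. Both $S(Z)$ and $S(Z\cup\{f\})$ are contained in $L\cap R$. This proves the claim.

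Now take a maximal chain of tight sets. Its first member is the intersection of all tight sets and its last member is their union. So for every essential $f$ there are consecutive members $Y\subsetneq Y'$ with $f\in Y'\setminus Y$. The sets $Y\cup(Z\cap Y')$ and $Y\cup((Z\cup\{f\})\cap Y')$ are tight, lie between $Y$ and $Y'$, and differ exactly in $f$. By maximality $Y'=Y\cup\{f\}$. Thus each essential edge has its own step in the chain.
\end{proof}

\subsection{The Algebraic Framework}

We want to shorten a long chain for one pair $(A,B)$ without harming any other pair. This requires an invariant that records all pairs and behaves well under gluing.

We use basic facts about the Zariski topology over $\mathbb{C}$ (see e.g.~\cite{harris}). A nonempty open subset of an irreducible variety is dense. The closure of the image of an irreducible variety under a rational map is irreducible. A proper closed subset of an irreducible variety has smaller dimension.

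Let $\calK(H)$ be the linear space of complex $V(H)\times V(H)$ matrices $K$ such that $K_{uv}=0$ whenever $u$ and $v$ are distinct and nonadjacent. The matrices need not be symmetric. For an invertible $K\in\calK(H)$, let $\Phi(K)$ be the $W\times W$ matrix with entries $(K^{-1})_{ab}$. We define
\[
\calV(H)=\overline{\{\Phi(K)\ |\ K\in\calK(H),\ \det K\ne0\}}\ \subseteq\ \mathbb{C}^{W\times W},
\]
where the bar denotes Zariski closure. This is an irreducible variety of dimension at most $r^2$. Isolated vertices without terminals have no effect on it.

\begin{lemma}
\label{lem:monotone}
If $H'$ is a minor of $H$, then $\calV(H')\subseteq\calV(H)$. In particular, either $\calV(H')=\calV(H)$ or $\dim\calV(H')<\dim\calV(H)$.
\end{lemma}

\begin{proof}
For a deletion we have $\calK(H')\subseteq\calK(H)$. So let $H'=H/uv$ with $u\ne v$. Let $P$ be the $V(H)\times V(H')$ zero-one matrix of the contraction map, and take an invertible $K'\in\calK(H')$. Every vertex and every edge of $H'$ has a preimage in $H$, so $K'=P^{T}KP$ for some $K\in\calK(H)$.

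Put $z=e_u-e_v$ and $K_t=K+tzz^T\in\calK(H)$. The square matrix $T=[\,P\mid e_u\,]$ is invertible. Since $z^TP=0$ and $z^Te_u=1$, we have
\[
T^TK_tT=\begin{pmatrix}K'&x\\ y^T&c+t\end{pmatrix},
\]
where $x$, $y$ and $c$ do not depend on $t$. For large $t$ this matrix is invertible, and its inverse tends to $\diag(K'^{-1},0)$ as $t\to\infty$. Hence $K_t^{-1}\to PK'^{-1}P^T$, and so $\Phi(K_t)\to\Phi(K')$. A variety is closed under limits, so $\Phi(K')\in\calV(H)$.
\end{proof}

\begin{lemma}
\label{lem:rank}
For all $A,B\subseteq W$, the maximum rank of the submatrix $M[A,B]$ over $M\in\calV(H)$ equals $\kappa_H(A,B)$.
\end{lemma}

\begin{proof}
Let $q=\kappa_H(A,B)$. Contract $q$ disjoint $A$--$B$ paths and take the identity matrix $I$ on the resulting minor. Then $\Phi(I)[A,B]$ contains a $q\times q$ identity matrix, and $\Phi(I)\in\calV(H)$ by Lemma~\ref{lem:monotone}.

Conversely, let $(L,R)$ be a separation of order $q$ with $A\subseteq L$ and $B\subseteq R$, and let $K\in\calK(H)$ be invertible. If a vector $x$ is supported on $R\setminus L$, then $Kx$ is supported on $R$, and $K^{-1}(Kx)$ vanishes on $L$. So the kernel of $K^{-1}[L,R]$ has dimension at least $|R\setminus L|$, and its rank is at most $|R|-|R\setminus L|=q$. Hence $\Phi(K)[A,B]$ has rank at most $q$. This is a closed condition, so it holds on all of $\calV(H)$.
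\end{proof}

Next we consider gluing. Let $Q$ be a graph without terminals, with distinct vertices $s_1,\ldots,s_q$. Fix terminals $b_1,\ldots,b_q$ and a map $\mu$ from a subset of $W$ to $V(Q)$. Let $F$ be a graph in which $b_1,\ldots,b_q$ lie at distinct vertices. We form $F\oplus Q$ from the disjoint union of $F$ and $Q$ in two steps. First we identify $b_i$ with $s_i$ for each $i$. Then we move every terminal $a$ in the domain of $\mu$ to $\mu(a)$.

\begin{lemma}[Replacement]
\label{lem:replace}
Let $F\oplus Q$ and $F'\oplus Q$ be formed with the same $s_i$, $b_i$ and $\mu$. If $\calV(F)=\calV(F')$, then $\calV(F\oplus Q)=\calV(F'\oplus Q)$.
\end{lemma}

\begin{proof}
Let $P$ be the zero-one matrix of the identification map, with rows indexed by the disjoint union of $V(F)$ and $V(Q)$. Let $D$ be the matrix with columns $e_{b_i}-e_{s_i}$. The kernel of $D^T$ is the column space of $P$. The matrices in $\calK(F\oplus Q)$ are exactly those of the form
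\[
K=P^TK_0P,\qquad K_0=\diag(K_F,K_Q),\quad K_F\in\calK(F),\quad K_Q\in\calK(Q).
\]

Assume that $K_0$ is invertible, put $J=K_0^{-1}$, and assume that
\[
C=D^TJD=\Phi(K_F)[b,b]+K_Q^{-1}[s,s]
\]
is invertible too. Here $b=(b_1,\ldots,b_q)$ and $s=(s_1,\ldots,s_q)$. These assumptions define an open set of pairs $(K_F,K_Q)$. It is nonempty, since identity matrices give $C=2I$.

Let $T=J-JDC^{-1}D^TJ$. Then $D^TT=0$, so $T=PX$ for some matrix $X$. Since $P^TD=0$, we get $KX=P^TK_0T=P^T$. As $P^T$ has full row rank, $K$ is invertible, and
\[
PK^{-1}P^T=J-JDC^{-1}D^TJ.
\]

To compute $\Phi(K)$ from this formula we only need entries of $J$ whose indices are terminals of $F$ or vertices of $Q$. Each such entry is zero, an entry of $\Phi(K_F)$, or an entry of $K_Q^{-1}$. Hence $\Phi(K)=\Psi(\Phi(K_F),K_Q)$ for a rational map $\Psi$ that does not depend on $F$.

The map $\Psi$ is defined on the open set $\Omega$ of pairs $(M,K_Q)\in\calV(F)\times\calK(Q)$ for which $K_Q$ and $M[b,b]+K_Q^{-1}[s,s]$ are invertible. The pairs $(\Phi(K_F),K_Q)$ considered above are dense in $\Omega$, and the corresponding matrices $K$ are dense in $\calK(F\oplus Q)$. Therefore $\calV(F\oplus Q)=\overline{\Psi(\Omega)}$, which depends on $F$ only through $\calV(F)$.
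\end{proof}

Our algorithms never compute the variety itself. By Lemma~\ref{lem:monotone} it suffices to compare dimensions, and this is a standard task (see Appendix~\ref{app:dim}).

\begin{proposition}
\label{prop:dim}
One can compute $\dim\calV(H)$ with error probability at most $\delta$, in time polynomial in the size of $H$, $r$ and $\log(1/\delta)$.
\end{proposition}

\subsection{Repairing a pair with $r^2$ edges}

Call $H$ \emph{reduced} if deleting any edge decreases $\dim\calV(H)$, and so does contracting any edge. By Lemma~\ref{lem:monotone}, every proper minor of a reduced graph has a strictly smaller variety. The next lemma is the heart of the paper.

\begin{lemma}
\label{lem:essential}
If $H$ is reduced, then for any $A,B\subseteq W$ it has at most $r^2$ edges that are $(A,B)$-essential.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chain} it suffices to show that $N\le r^2$ for every chain $Y_0\subsetneq\dots\subsetneq Y_N$ of tight sets. Fix disjoint $A$--$B$ paths $\pi_1,\ldots,\pi_q$, where $q=\kappa_H(A,B)$. Let $b_i\in B$ be a terminal at the last vertex of $\pi_i$.

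To \emph{collapse} a set of edges means to contract those that lie on the paths and to delete the others. Let $H_j$ be obtained from $H$ by collapsing $E\setminus Y_j$. The terminals $b_1,\ldots,b_q$ lie at distinct vertices of $H_j$, because the paths are disjoint. Moreover, $H_{j-1}$ is obtained from $H_j$ by collapsing $Y_j\setminus Y_{j-1}$. Hence
\[
\calV(H_0)\subseteq\calV(H_1)\subseteq\dots\subseteq\calV(H_N).
\]
We show that all these inclusions are strict. Then each of them raises the dimension, and $N\le r^2$ follows.

Suppose that $\calV(H_{j-1})=\calV(H_j)$. Let $Q$ be the graph with vertex set $R(Y_j)$ and edge set $E\setminus Y_j$. Let $s_i$ be the vertex of $S(Y_j)$ on $\pi_i$. Let $\mu$ send each terminal that lies in $R(Y_j)$ to its position in $H$.

We check that gluing $Q$ to $H_j$ restores $H$. By Proposition~\ref{prop:cross}, the contracted part of $\pi_i$ is exactly its segment from $s_i$ to $b_i$. So in $H_j$ the terminal $b_i$ marks the image of $s_i$. The vertices outside $R(Y_j)$ are not incident with any collapsed edge. The only vertices of $R(Y_j)$ that can be incident with edges of $Y_j$ are $s_1,\ldots,s_q$. Consequently $H_j\oplus Q$ is the graph $H$ with its original terminals, plus possibly some isolated vertices without terminals.

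It follows that $H_{j-1}\oplus Q$ is, up to such vertices, the graph $H$ with $Y_j\setminus Y_{j-1}$ collapsed. This is a proper minor of $H$. By the Replacement Lemma its variety equals $\calV(H)$, which is impossible because $H$ is reduced.
\end{proof}

Now let $H$ be a minor of $G$ with $\kappa_H(A,B)<\kappa_G(A,B)$. We store $H$ by recording, for each edge of $E(G)\setminus E(H)$, whether it was deleted or contracted. Pseudocode~\ref{alg:repair} restores the connectivity between $A$ and $B$. It first keeps a minimal set of additional edges and then reduces the graph.

\begin{algorithm}
\caption{\label{alg:repair}Restoring the connectivity of one pair.}
\begin{algorithmic}[1]
\Procedure{Repair}{$H,A,B$}
\State $G'\gets G$.
\For{each $f\in E(G)\setminus E(H)$}
  \State Apply the recorded operation on $f$ to $G'$, unless this decreases $\kappa_{G'}(A,B)$.
\EndFor
\State $H'\gets G'$.
\While{deleting or contracting some edge of $H'$ preserves $\dim\calV(H')$}
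  \State Apply this operation to $H'$.
\EndWhile
\State \Return $H'$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

The output need not contain $H$ as a minor, since the second loop may also remove edges of $H$. Nevertheless its variety contains $\calV(H)$.

\begin{lemma}
\label{lem:repair}
If all dimensions are computed correctly, {\sc Repair} returns a minor $H'$ of $G$ such that
\[
|E(H')|\le|E(H)|+r^2
\quad\text{and}\quad
\dim\calV(H')\ge\dim\calV(H)+\kappa_G(A,B)-\kappa_H(A,B).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:monotone} we have $\calV(H')=\calV(G')$. Lemma~\ref{lem:rank} then gives $\kappa_{H'}(A,B)=\kappa_{G'}(A,B)=\kappa_G(A,B)$.

Consider an edge $f\in E(H')\setminus E(H)$. The first loop refused its operation, because the resulting graph had connectivity below $\kappa_G(A,B)$. Applying the same operation to $H'$ gives a minor of that graph. So $f$ is $(A,B)$-essential in $H'$. Since $H'$ is reduced, there are at most $r^2$ such edges by Lemma~\ref{lem:essential}.

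For the second inequality, pass from $G'$ to $H$ by applying the refused operations one at a time. The value $\kappa(A,B)$ falls from $\kappa_G(A,B)$ to $\kappa_H(A,B)$, by at most one in each step. The dimension never grows. By Lemmas~\ref{lem:monotone} and~\ref{lem:rank} it falls whenever $\kappa(A,B)$ does.
\end{proof}

\subsection{Preserving all pairs with $r^4$ edges}

Let $W$ be a set of $r$ vertices of $G$. Start with the minor $H$ in which all edges are deleted. As long as some pair satisfies $\kappa_H(A,B)<\kappa_G(A,B)$, replace $H$ by the output of {\sc Repair} for this pair.

Each call raises $\dim\calV(H)$, so there are at most $r^2$ calls. Each call adds at most $r^2$ edges. At the end $\kappa_H(W,W)=r$, so the terminals lie at distinct vertices.

\begin{theorem}
\label{th:cuts}
For every graph $G$ and every set $W$ of $r$ vertices there is a minor $H$ of $G$ with at most $r^4$ edges, in which the vertices of $W$ stay distinct, such that $\kappa_H(A,B)=\kappa_G(A,B)$ for all $A,B\subseteq W$.\qed
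\end{theorem}

This proof does not say how to find a pair that needs repair. In Section~\ref{sec:treewidth} the oracle will supply the pairs.

\section{Reducibility (with an oracle)}
\label{sec:reduction}

In~\cite{ckpw} the reducer creates all instances before any of them is solved. We let the reducer and the merger alternate, as in~\cite{hkp}.

From now on the \emph{size} of a graph is its number of vertices plus its number of edges, and minors may also lose isolated vertices. An \emph{$\alpha$-approximate oracle}, for $\alpha\ge1$, takes a graph $H$ and returns in one step a tree decomposition of width at most $\alpha\tw(H)$. We may assume that this decomposition has at most $|V(H)|$ nodes.

A \emph{$c$-approximate Turing kernel of size $g$} for {\sc Treewidth} is a polynomial-time algorithm with an oracle that has the following properties for every $\alpha\ge1$ and every $\alpha$-approximate oracle:
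\begin{itemize}
\item On a graph of treewidth $k$, every query has size at most $g(k)$.
\item The output is a tree decomposition of the input graph of width at most $c\alpha k$.
\end{itemize}
The algorithm does not know $\alpha$, and $g$ does not depend on $\alpha$. Our kernel is \emph{zero-error}: both properties always hold, and the running time is polynomial in expectation.

We use two published algorithms. Feige, Hajiaghayi and Lee~\cite{fhl} find a tree decomposition of width $O(k\sqrt{\log k})$ in polynomial time. We need this only to make the query size independent of $\alpha$. Bodlaender~\cite{bodlaender} decides in linear time, for each fixed $k_0$, whether $\tw(G)\le k_0$, and if so finds an optimal decomposition. We need this only to absorb an additive constant.

\section{Treewidth}
\label{sec:treewidth}

A separation $(L,R)$ of $G$ \emph{splits} a set $U\subseteq V(G)$ if
\[
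|L\cap R|<\min\{|U\cap L|,|U\cap R|\}.
\]
A separation that splits a subset of $U$ also splits $U$. Our merger is the following known lemma~\cite{bd,korhonen}. Appendix~\ref{app:merge} proves it in the form stated here.

\begin{lemma}
\label{lem:merge}
Suppose we are given a tree decomposition of $G$, a largest bag $U$, and a separation that splits $U$. Then in polynomial time one can find a tree decomposition of $G$ with at most $n$ nodes, no bag larger than $U$, and fewer bags of size $|U|$.
\end{lemma}

\subsection{Splitting a bag}

Fix a rational $\eps\in[0,1]$. For $\eps=0$, terms with $\eps$ in the denominator are read as $\infty$. Let $W$ be a set of $r$ vertices of a large bag. We try to split $W$ by showing the oracle a small minor $H$. A narrow decomposition of $H$ proposes a way to divide $W$, by the usual balancing argument.

\begin{proposition}
\label{prop:balance}
Given a tree decomposition of $H$ of width $w$, one can find in polynomial time sets $A,B\subseteq W$ with $|A|,|B|\ge r/3$ and $\kappa_H(A,B)\le w+1$.
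\end{proposition}

\begin{proof}
Some bag $S$ has the property that each component of $H-S$ carries at most $r/2$ terminals. To find it, start at any node and move towards the component with more than $r/2$ terminals as long as there is one. The walk never turns back, so it stops.

If some component carries at least $r/3$ terminals, let $X$ be its vertex set. Otherwise add components to $X$ until it carries at least $r/3$ terminals or none is left. In both cases each of $X$ and $V(H)\setminus(X\cup S)$ carries at most $2r/3$ terminals. Let $A$ and $B$ be the sets of terminals on the two sides of the separation $(X\cup S,V(H)\setminus X)$.
\end{proof}

One maximum flow computation tests the proposal in $G$. If $\kappa_G(A,B)<r/3$, we have split $W$. Otherwise $H$ has lost much connectivity between $A$ and $B$, and we repair it. This is procedure {\sc Split} in Pseudocode~\ref{alg:main}. In each query we leave out loops, parallel copies of edges, and isolated vertices without terminals.

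\begin{algorithm}
\caption{\label{alg:main}The reduction for {\sc Treewidth}.}
\begin{algorithmic}[1]
\Procedure{Split}{$W$}
\State $r\gets|W|$; $H\gets G$ with all edges deleted.
\Loop
  \State Ask the oracle for a tree decomposition of $H$; let $w$ be its width.
  \State {\bf if} $r\le(3+\eps)(w+1)$ {\bf then return} {\sc fail}.
  \State Find $A,B$ by Proposition~\ref{prop:balance}.
  \If{$\kappa_G(A,B)<r/3$}
    \State \Return a separation $(L,R)$ of $G$ of minimum order with $A\subseteq L$, $B\subseteq R$.
  \EndIf
  \State $H\gets$ {\sc Repair}$(H,A,B)$.
\EndLoop
\EndProcedure
\vspace{2mm}
\Procedure{Main}{}
\State $\mathcal{T}\gets$ a tree decomposition of width $O(k\sqrt{\log k})$; $r\gets1$.
\While{a largest bag $U$ of $\mathcal{T}$ has at least $r$ vertices}
  \State Call {\sc Split}$(W)$ for any $W\subseteq U$ with $|W|=r$.
  \State {\bf if} it fails {\bf then} $r\gets r+1$ {\bf else} improve $\mathcal{T}$ by Lemma~\ref{lem:merge}.
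\EndWhile
\State \Return $\mathcal{T}$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:split}
{\sc Split} can be implemented in expected polynomial time so that all queries are minors of $G$ of size $O(\min\{r^4,r^3/\eps\})$. It either returns a separation that splits $W$, or fails after an oracle answer of width $w$ with $r\le(3+\eps)(w+1)$.
\end{lemma}

\begin{proof}
A returned separation has order less than $r/3\le\min\{|A|,|B|\}$, so it splits $W$. The graph $H$ is always a minor of $G$. Neither fact depends on the correctness of the computed dimensions.

Assume first that all dimensions are computed correctly. Whenever {\sc Repair} is called,
\[
\kappa_G(A,B)-\kappa_H(A,B)\ \ge\ \frac r3-(w+1)\ >\ \frac r3-\frac r{3+\eps}\ \ge\ \frac{\eps r}{12}.
\]
The left-hand side is an integer. By Lemma~\ref{lem:repair}, each call therefore raises $\dim\calV(H)$ by at least $\max\{1,\eps r/12\}$. So there are at most $t=\min\{r^2,12r/\eps\}$ calls, and $H$ never has more than $tr^2$ edges. A query has at most $r+2|E(H)|$ vertices, which gives the size bound.

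An error-free run computes polynomially many dimensions. By Proposition~\ref{prop:dim} we can make all of them correct with probability at least $1/2$. We restart the procedure, before the next query, whenever it has made more than $t$ repairs or $H$ has more than $tr^2$ edges. Then the size bound always holds, and the expected number of attempts is at most two.
\end{proof}

\subsection{$(3+\eps)$-approximation with queries of size $O(k^3\log^{3/2}k)$}

Now consider procedure {\sc Main}. The variable $r$ grows at most $n$ times. Every other iteration decreases the number of largest bags, without creating a larger one. Since the decomposition has at most $n$ nodes after each such iteration, there are $O(n^2)$ iterations in total.

Every query is a minor of $G$, so its treewidth is at most $k$ and the answer has width $w\le\alpha k$. Hence {\sc Split} can fail only if $r\le(3+\eps)(\alpha k+1)$, and $r=O(\alpha k)$ throughout. In every call of {\sc Split} we also have $r\le|U|=O(k\sqrt{\log k})$.

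Finally, let $r^*$ be the value of $r$ in the last call that failed, and let $w^*$ be the width of the oracle answer that caused the failure. Such a call exists, as the loop cannot end while $r=1$. When the loop ends, all bags have at most $r^*\le(3+\eps)(w^*+1)$ vertices. Together with Lemma~\ref{lem:split} this proves our main result.

\begin{theorem}
\label{th:main}
Let $\eps\in[0,1]$ be rational. Given a graph $G$ of treewidth $k$ and an $\alpha$-approximate oracle, Pseudocode~\ref{alg:main} finds in expected polynomial time a tree decomposition of $G$ with bags of size at most
\[
(3+\eps)(w^*+1)\ \le\ (3+\eps)(\alpha k+1),
\]
where $w^*$ is the width of one of the oracle answers. All queries are minors of $G$ of size $O(\min\{\rho^4,\rho^3/\eps\})$, where $\rho=k\cdot\min\{\alpha,\sqrt{\log k}\}$.\qed
\end{theorem}

\begin{corollary}
\label{cor:kernel}
For every fixed $\eps>0$, {\sc Treewidth} has a zero-error $(3+\eps)$-approximate Turing kernel of size $O(k^3\log^{3/2}k)$.
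\end{corollary}

\begin{proof}
We may assume that $\eps\le1$ is rational. If $k\le6/\eps$, Bodlaender's algorithm solves the instance exactly. Otherwise apply Theorem~\ref{th:main} with $\eps/2$. The width is at most $(3+\eps/2)\alpha k+3\le(3+\eps)\alpha k$.
\end{proof}

\subsection{Special Case: An Exact Oracle}

Put $\alpha=1$ in Theorem~\ref{th:main}, and let $H$ be the query whose answer has width $w^*$. Then $\tw(H)=w^*$. The output has a bag with at least $k+1$ vertices, so $k+1\le(3+\eps)(\tw(H)+1)$. Thus one of the queries is a sparsifier.

\begin{theorem}
\label{th:sparsifier}
For every $\eps\in(0,1]$, every graph of treewidth $k$ has a minor $H$ of size $O(k^3/\eps)$ with $\tw(H)+1\ge(k+1)/(3+\eps)$. It also has a minor $H$ of size $O(k^4)$ with $\tw(H)+1\ge(k+1)/3$.\qed
\end{theorem}

\section{Consequences and limits of the reduction}
\label{sec:remarks}

What does the reduction give when the oracle is a real algorithm? It converts any trade-off between time and ratio that is stated in terms of $n$ into one stated in terms of $k$.

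\begin{corollary}
Suppose that {\sc Treewidth} has a $\beta(n)$-approximation running in time $T(n)$, where $\beta$ and $T$ are nondecreasing. Then it has a $4\beta(N)$-approximation running in expected time $T(N)\,n^{O(1)}$, where $N=O(k^3\log^{3/2}k)$.
\end{corollary}

\begin{proof}
Use the algorithm as the oracle in Corollary~\ref{cor:kernel} with $\eps=1$. All queries have at most $N$ vertices, so all answers are $\beta(N)$-approximate.
\end{proof}

\begin{corollary}
\label{cor:poly}
Given a graph of treewidth $k$, one can find in expected polynomial time a minor $H$ of size $O(k^3\log^{3/2}k)$ with $\tw(H)+1=\Omega(k/\sqrt{\log k})$.
\end{corollary}

\begin{proof}
Use the algorithm of~\cite{fhl} as the oracle in Theorem~\ref{th:main} with $\eps=1$. Return the query $H$ whose answer has width $w^*$. Then $(k+1)/4\le w^*+1=O((\tw(H)+1)\sqrt{\log k})$.
\end{proof}

Can the bounds be improved? The $k\times k$ grid has treewidth $k$ and all its minors are planar. A planar graph with $N$ vertices has treewidth $O(\sqrt N)$. So the best possible size in Theorem~\ref{th:sparsifier}, for a constant loss, lies between $\Omega(k^2)$ and $O(k^3)$.

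The factor $3$ comes from dividing the terminals into two sides. A natural way to lower it would be to preserve cuts into three or more parts, but Lemma~\ref{lem:rank} does not cover them. We also do not know whether the randomness in Proposition~\ref{prop:dim} can be avoided, or whether a single query can suffice.

\appendix

\section{Computing the Dimension}
\label{app:dim}

\begin{proof}[Proof of Proposition~\ref{prop:dim}]
Let $h=|V(H)|$. Over $\mathbb{C}$, the dimension of the closure of the image of a rational map equals the maximum rank of its Jacobian~\cite{harris}. The Jacobian of $\Phi$ has $r^2$ rows and one column for each free entry of $K$. Its entries are
\[
\frac{\partial\,\Phi(K)_{ab}}{\partial K_{uv}}=-(K^{-1})_{au}(K^{-1})_{vb}.
\]
After multiplication by $(\det K)^2$ they become polynomials of degree at most $2h$.

Take a largest square submatrix whose determinant is not identically zero, and multiply this determinant by $\det K$. We get a nonzero polynomial of degree at most $3hr^2$. Wherever it does not vanish, $K$ is invertible and the Jacobian has rank $\dim\calV(H)$.

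Choose the free entries of $K$ independently and uniformly from a set of at least $3hr^2/\delta$ consecutive integers starting at $1$. By the Schwartz--Zippel lemma the polynomial vanishes with probability at most $\delta$. We compute $K^{-1}$ and the rank of the Jacobian by Gaussian elimination over $\mathbb{Q}$, and answer $0$ if $K$ is singular.
\end{proof}

\section{Improving a Tree Decomposition}
\label{app:merge}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Let $(U_t)_{t\in V(T)}$ be the bags, and root $T$ at the node with bag $U$. The \emph{depth} of a vertex is the smallest depth of a node whose bag contains it. Let $A$ and $B$ be the intersections of $U$ with the two sides of the given separation.

Among the separations $(L,R)$ with $A\subseteq L$ and $B\subseteq R$, choose one that first minimizes the size of $S=L\cap R$ and then the total depth of $S$. This is a minimum weight vertex cut computation, where a vertex has weight $n|V(T)|$ plus its depth. We have $|S|<\min\{|A|,|B|\}$.

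Let $D_t$ be the set of vertices that occur only in bags of proper descendants of $t$. Put $S_t=S\cap D_t$ and
\[
U_t^L=(U_t\cap L)\cup S_t,\qquad U_t^R=(U_t\cap R)\cup S_t.
\]
The bags $U_t^L$ arise by restricting the decomposition to $L$ and extending the occurrences of each vertex of $S$ up to the root. So they form a tree decomposition of $G[L]$ whose root bag contains $S$. The same holds for $U^R_t$ and $G[R]$. Joining the two roots by an edge gives a tree decomposition of $G$.

\medskip
\noindent
{\bf Claim.} If $S_t\ne\emptyset$, then $|U_t^L|<|U_t|$ and $|U_t^R|<|U_t|$.

\medskip
\noindent
{\em Proof of the Claim.} Let $L'=L\cup U_t\cup D_t$ and $R'=R\setminus D_t$. All neighbors of $D_t$ lie in $U_t\cup D_t$, so $(L',R')$ is a separation. We have $A\subseteq L'$, and $B\subseteq R'$ because $D_t\cap U=\emptyset$. Moreover,
\[
L'\cap R'=(S\setminus S_t)\cup(U_t\setminus L).
\]
Every vertex of $U_t$ has smaller depth than every vertex of $S_t$. So $|U_t\setminus L|\le|S_t|$ would contradict the choice of $(L,R)$. Hence $|U_t^L|=|U_t|-|U_t\setminus L|+|S_t|<|U_t|$. The proof for $U_t^R$ is symmetric.

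\medskip
If $S_t=\emptyset$, both new bags are subsets of $U_t$. They cannot both have size $|U|$, since then $U_t\subseteq S$ while $|S|<|U|$. At the root both are proper subsets of $U$: the inclusion $U\subseteq L$ would give $B\subseteq S$, and $U\subseteq R$ would give $A\subseteq S$.

Thus no new bag is larger than the bag it came from, and the number of bags of size $|U|$ has decreased. Finally, while some bag is contained in an adjacent bag, we contract the tree edge between them and keep the larger bag. This leaves at most $n$ nodes.
\end{proof}

\end{document}
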